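\documentclass[11pt]{article}
\usepackage[a4paper,margin=3cm]{geometry}
\usepackage{amsfonts,amssymb,amsthm,amsmath}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}

\renewcommand\geq{\geqslant}
\renewcommand\leq{\leqslant}
\newcommand\K{\mathbb K}
\newcommand\Z{\mathbb Z}
\newcommand\A{\mathbb A}
\renewcommand\P{\mathbb P}
\newcommand\m{\mathfrak m}

\begin{document}

\title{Skew lines in $\P^3$ and the containment problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every $r\geq 2$ we construct, in characteristic zero, a finite set of pairwise disjoint lines in $\P^3$ whose ideal satisfies $I^{(2r-1)}\nsubseteq I^r$. Thus the containment $I^{(2r)}\subseteq I^r$ of Ein, Lazarsfeld and Smith is optimal for all $r\geq2$, even for smooth unions of lines. Malara and Szpond treated the case $r=2$ using arrangements which are not cones, but which are locally cones over planar counterexamples. In our examples the containment holds locally at every point of $\P^3$.

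\medskip\noindent
\textbf{Keywords} containment problem, symbolic powers, skew lines, star configurations

\noindent
\textbf{Mathematics Subject Classification} 14N20 $\cdot$ 13F20 $\cdot$ 13A15 $\cdot$ 14C20
\end{abstract}

\section{Introduction}
This note compares symbolic and ordinary powers of ideals of lines. We work over an algebraically closed field $\K$ of characteristic $0$.

\begin{definition}[Symbolic power]
Let $I$ be a homogeneous radical ideal in $R=\K[\P^N]$. Its $m$-th symbolic power is
$$I^{(m)}=\bigcap_{P}\left(I^mR_P\cap R\right),$$
where $P$ runs through the minimal primes of $I$.
\end{definition}

\begin{problem}[The containment problem]\label{prob}
Given a class of ideals, find the pairs $(m,r)$ such that $I^{(m)}\subseteq I^r$ for every $I$ in the class.
\end{problem}

The basic sufficient condition was found in \cite{ELS01} and extended to positive characteristic by Hochster and Huneke \cite{HH02}.

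\begin{theorem}[Ein, Lazarsfeld, Smith]\label{ELS}
If $I$ is the ideal of a reduced subscheme of pure codimension $e$ in $\P^N$, then $I^{(m)}\subseteq I^r$ whenever $m\geq er$.
\end{theorem}

Bocci and Harbourne \cite{BH10} used star configurations to show that the coefficient $e$ cannot be decreased. This leaves room for subtracting a constant, and the following was proposed in \cite[Conjecture 8.4.3]{PSC}.

\begin{conjecture}[Harbourne]\label{conj}
In Theorem \ref{ELS} it suffices that $m\geq er-e+1$.
\end{conjecture}

Dumnicki, Szemberg and Tutaj-Gasi\'nska \cite{DST13} disproved this with $12$ points in $\P^2$ for which $I^{(3)}\nsubseteq I^2$. Their example belongs to the series of Fermat configurations, treated by Harbourne and Seceleanu in \cite{HS15}. The latter paper also gives counterexamples with larger $r$ in positive characteristic.

The work closest to ours is \cite{MS18}. There Malara and Szpond proved that $I^{(3)}\nsubseteq I^2$ for certain arrangements of lines in $\P^3$ which do not all pass through one point. Their result was extended to flats of codimension two in \cite{MS17,Dra17} and to other reflection arrangements in \cite{DS21}, always for $r=2$. The arrangements of \cite{MS18} are not cones. Near a coordinate vertex, however, they coincide with the cone over a planar Fermat configuration, so the containment already fails in the local ring of that vertex.

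For pairwise disjoint lines there is no local reason for failure, since $I^{(r)}$ and $I^r$ then define the same sheaf. No counterexample consisting of disjoint lines seems to have been known, even for $r=2$. We show that such counterexamples exist for all exponents.

\begin{maintheorem}
For every $r\geq 2$ there is a finite set of pairwise disjoint lines in $\P^3$ whose ideal $I$ satisfies
$$I^{(2r-1)}\nsubseteq I^r.$$
\end{maintheorem}

Together with Theorem \ref{ELS}, this solves Problem \ref{prob} for skew lines in $\P^3$: for $r\geq2$, the containment holds for all such arrangements if and only if $m\geq 2r$. Theorem \ref{thm:main} below is more precise. In particular, one arrangement can serve for any prescribed finite range of exponents.

We start with points in $\P^2$, namely the nodes of a union of lines $B=0$ together with many points of high multiplicity on a second curve $A=0$ through these nodes. We lift the points to a double cover $\P^1\times\P^1$ and interpret them as lines in $\P^3$. The form $AB^{r-1}$ gives the non-containment. Counterexamples are known to persist under faithfully flat extensions \cite{Ake17}, but this does not apply here. The ideal of the lines contains forms of very unbalanced bidegree which do not come from the plane, and Section \ref{sec:twisted} is devoted to controlling them.

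\section{Arrangements of skew lines}\label{sec:skew}
We use the correspondence between points of $\P^1\times\P^1$ and lines in $\P^3$ which Guardo, Harbourne and Van Tuyl applied to symbolic powers in \cite{GHV13}.

Give $R=\K[x,y,z,w]$ the bigrading in which $x,y$ have bidegree $(1,0)$ and $z,w$ have bidegree $(0,1)$, and put $\m=(x,y,z,w)$. Let $\A^2\subset\P^1\times\P^1$ be the chart with coordinates $\xi=y/x$ and $\eta=w/z$. We identify a form $G$ of bidegree $(a,b)$ with the polynomial $G(1,\xi,1,\eta)$, which has degree at most $a$ in $\xi$ and at most $b$ in $\eta$. A point $p=(\xi_0,\eta_0)$ determines the line $L_p\subset\P^3$ with ideal $(y-\xi_0x,\,w-\eta_0z)$.

\begin{lemma}\label{lem:lines}
Let $Y\subset\A^2$ be a finite set on which both $\xi$ and $\eta$ are injective. Then the lines $L_p$, $p\in Y$, are pairwise disjoint. Their ideal $I$ is bihomogeneous, and a bihomogeneous form lies in $I^{(m)}$ if and only if it vanishes to order at least $m$ at every point of $Y$.
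\end{lemma}
\begin{proof}
The ideals of any two of the lines add up to $\m$. We have $I^{(m)}=\bigcap_p I(L_p)^m$, and the last claim follows by expanding a form in the variables $x$, $y-\xi_0x$, $z$, $w-\eta_0z$.
\end{proof}

Triples $q=(q_0,q_1,q_2)$ of forms of bidegree $(1,1)$ form an affine space of dimension $12$. If the $q_i$ have no common zero on $\P^1\times\P^1$, they define a double cover $\pi:\P^1\times\P^1\to\P^2$. The points of $\pi^{-1}(P)$ are said to lie \emph{above} $P$. Throughout, ``general'' means belonging to a suitable non-empty Zariski open set.

\begin{definition}[Admissible triple]
The triple $q$ is \emph{admissible} for a finite set $Z\subset\P^2$ if it defines a double cover $\pi$, the set $\pi^{-1}(Z)$ consists of $2|Z|$ points of $\A^2$, and both $\xi$ and $\eta$ are injective on this set.
\end{definition}

Admissibility is an open condition on $q$ and the points of $Z$ jointly. Moreover, every $Z$ has an admissible triple. Indeed, let $T$ be an invertible $3\times3$ matrix, regard its rows $T_0,T_1,T_2$ as linear forms on $\P^2$, and define $q$ by
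\begin{equation}\label{eq:sym}
T_0(q)=1,\qquad T_1(q)=\xi+\eta,\qquad T_2(q)=\xi\eta .
\end{equation}
The points above $P$ are $(t_1,t_2)$ and $(t_2,t_1)$, where $t_1,t_2$ are the roots of
\begin{equation}\label{eq:quadratic}
T_0(P)\,t^2-T_1(P)\,t+T_2(P).
\end{equation}
For general $T$, the quadratics attached to the points of $Z$ have two distinct roots each and are pairwise coprime.

\section{Lattice configurations in $\P^2$}\label{sec:plane}
In coordinates $(X_0:X_1:X_2)$ consider the linear forms
$$\ell_t=t^3X_0+tX_1+X_2,\qquad t\in\K .$$
They are dual to the points of a cuspidal cubic. Lines dual to points of a cubic also underlie the B\"or\"oczky counterexample in \cite{Real}, although we use them differently. Put
$$U=\{u\in\K^3:\ u_1+u_2+u_3=0\},\qquad \Lambda=U\cap\Z^3,$$
and attach to $u\in U$ the point
$$P(u)=(1:\ u_1u_2+u_1u_3+u_2u_3:\ -u_1u_2u_3).$$
Forms on $\P^2$ are always evaluated with $X_0=1$. Thus
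\begin{equation}\label{eq:cubic}
\ell_t(P(u))=(t-u_1)(t-u_2)(t-u_3).
\end{equation}
The map $u\mapsto P(u)$ is \'etale wherever $\Delta(u)=(u_1-u_2)(u_1-u_3)(u_2-u_3)$ is non-zero.

For $s\geq3$ let $B=\ell_1\ell_2\cdots\ell_s$, and let $S$ be the set of pairwise intersections of these $s$ lines. No two of them meet on $X_0=0$. By \eqref{eq:cubic} no three are concurrent, since three positive integers cannot add up to $0$. So $S$ is a star configuration, and its ideal is generated by $B/\ell_1,\dots,B/\ell_s$, see \cite[Proposition 2.3]{GHMN}.

\begin{lemma}\label{lem:A}
Let $m\geq1$, let $E\subset\K\setminus\{1,\dots,s\}$ be a finite set with $m|E|\leq s$, and let $\theta:E\to\K$ be any function. There is a form $A$ of degree $s$ vanishing on $S$ such that, for every $u\in U$ with distinct coordinates in $E$, the function
$$A/B-\bigl(\theta(u_1)+\theta(u_2)+\theta(u_3)\bigr)$$
vanishes to order at least $m$ at $P(u)$.
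\end{lemma}
\begin{proof}
The functions $g(t)=\sum_{i=1}^s c_i/(i-t)$ are exactly the quotients of polynomials of degree less than $s$ by $\prod_i(t-i)$. By Hermite interpolation, we can choose the $c_i$ so that $g-\theta(t_0)$ vanishes to order at least $m$ at each $t_0\in E$. Put
$$A=\sum_{i=1}^s c_i\,(3i^2X_0+X_1)\,B/\ell_i .$$
The logarithmic derivative of \eqref{eq:cubic} gives $(A/B)(P(u))=g(u_1)+g(u_2)+g(u_3)$. The claim follows because $P$ is \'etale at the points in question.
\end{proof}

The subset $\{v\in\Lambda: v_j=k\}$ is called the \emph{row} $(j,k)$. The rows of a subset of $\Lambda$ are the rows which meet it.

\begin{definition}[Row sum]
A function on a subset of $\Lambda$ is a \emph{row sum of degree $d$} if it has the form
$$v\longmapsto g_{1,v_1}(v)+g_{2,v_2}(v)+g_{3,v_3}(v),$$
where each $g_{j,k}$ is a polynomial on $U$ of degree at most $d$. The polynomials belonging to different rows are unrelated.
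\end{definition}

\begin{lemma}\label{lem:rowsum}
Let $\delta\geq0$, and let $G$ be a form of degree at most $s+\delta$ vanishing on $S$. Let $u\in U$ and $\Omega\subset\Lambda$ be such that $B$ has no zero in $P(u+\Omega)$. Then
$$v\longmapsto \Delta(u+v)\cdot(G/B)(P(u+v))$$
is a row sum of degree $3\delta+4$ on $\Omega$.
\end{lemma}
\begin{proof}
Write $G/B=\sum_i p_i/\ell_i$ with $\deg p_i\leq\delta+1$, and put $u'=u+v$. By \eqref{eq:cubic} and partial fractions, the function equals
$$\sum_{j=1}^3\ \frac{\Delta(u')}{\prod_{l\neq j}(u'_j-u'_l)}\ \sum_{i=1}^s\frac{p_i(P(u'))}{i-u'_j}.$$
The first fraction is linear in $v$, the polynomial $p_i(P(u'))$ has degree at most $3\delta+3$, and $i-u'_j$ depends only on $v_j$.
\end{proof}

We now single out one particular row sum. The set
$$\Gamma=\{0,\pm1,\pm2,\pm4,\pm8,\pm16\}$$
is a complete system of residues modulo $11$. Let $\gamma(k)\in\Gamma$ be the representative of $k\in\Z$, and put
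$$\varphi(v)=\gamma(v_1)+\gamma(v_2)+\gamma(v_3),\qquad \Lambda_0=\{v\in\Lambda:\ \varphi(v)=0\}.$$
The function $\varphi$ is constant on the cosets of $11\Lambda$. It vanishes at all permutations of $(k,-k,0)$, and
\begin{equation}\label{eq:values}
\varphi(1,2,-3)=11,\qquad \varphi(2,4,-6)=22 .
\end{equation}
The next lemma says that $\varphi$ is determined by its zeros, up to a polynomial factor. Its first step is the classical difference argument for functional equations of Fr\'echet type.

\begin{lemma}\label{lem:rigid}
For every $d$ there is an integer $D\geq0$ with the following property. For every finite set $V\subset\Lambda$ there is a finite set $W\subset\Lambda_0$ such that any row sum of degree $d$ vanishing on $W$ agrees on $V$ with $\Theta\varphi$, for some polynomial $\Theta$ of degree at most $D$.
\end{lemma}
\begin{proof}
Suppose first that a row sum $g=g_1+g_2+g_3$, where $g_j(v)=g_{j,v_j}(v)$, vanishes on all of $\Lambda_0$. Let $\tau_1,\tau_2,\tau_3$ be the shifts by $11(0,1,-1)$, $11(-1,0,1)$ and $11(1,-1,0)$. Then $\tau_1\tau_2\tau_3=1$ and $(\tau_j-1)^{d+1}g_j=0$. On a coset $c+11\Lambda\subset\Lambda_0$, the function $g_1=-g_2-g_3$ is therefore killed by
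$$(\tau_1-1)^{d+1}\qquad\text{and}\qquad(\tau_2-1)^{d+1}(\tau_3-1)^{d+1}.$$
As Laurent polynomials in $\tau_1,\tau_2$, these have $(1,1)$ as their only common zero. So the ideal they generate contains $(\tau_1-1,\tau_2-1)^{D+1}$, with $D$ depending only on $d$. Hence $g_1$ agrees on the coset with a polynomial of degree at most $D$.

The agreement extends to every row $(1,k)$ with $k\equiv c_1 \pmod{11}$, because on such a row both functions are polynomials and they coincide at infinitely many points. Every residue occurs as $c_1$, and the same argument applies to $g_2$ and $g_3$. We obtain polynomials $\Theta_{j,a}$, $a\in\Gamma$, of degree at most $D$ with
$$g_j(v)=\Theta_{j,\gamma(v_j)}(v)\qquad\text{for all } v\in\Lambda .$$
Cosets of $11\Lambda$ are Zariski dense in $U$, so
$$\Theta_{1,a_1}+\Theta_{2,a_2}+\Theta_{3,a_3}=0\qquad\text{whenever } a_1+a_2+a_3=0,\quad a_j\in\Gamma .$$
Subtracting $\Theta_{j,0}$ from every $\Theta_{j,a}$ changes neither these equations nor $g$, so assume that $\Theta_{j,0}=0$. The permutations of $(a,-a,0)$ give $\Theta_{i,a}=-\Theta_{j,-a}$ for $i\neq j$. Thus $\Theta_{j,a}=\Theta_a$ is independent of $j$, and $\Theta_{-a}=-\Theta_a$. The triples $(a,a,-2a)$ give $\Theta_{2a}=2\Theta_a$ for $a=1,2,4,8$. Hence $\Theta_a=a\Theta_1$ for all $a\in\Gamma$, that is, $g=\Theta_1\varphi$.

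Now regard the coefficients of all the $g_{j,k}$ as unknowns. Each value $g(v)$ is a linear form in finitely many of them. The desired conclusion on $V$ is the vanishing of finitely many further linear forms. We have shown that these vanish on all solutions of the system $g(v)=0$, $v\in\Lambda_0$. So they are finite linear combinations of its equations, and we let $W$ index the equations used.
\end{proof}

\section{Lattice configurations in $\P^1\times\P^1$}\label{sec:twisted}
We now prove counterparts of Lemmas \ref{lem:rowsum} and \ref{lem:rigid} for forms of unbalanced bidegree. It is essential that the sizes of the sets involved do not depend on how unbalanced the bidegree is.

Fix an integer $C\geq0$. For a triple $q$ write
$$Q_t=\ell_t(q)=\sigma_t(\xi)\,\eta+\widetilde\sigma_t(\xi),\qquad Q'_t=3t^2q_0+q_1,$$
where $\sigma_t$ and $\widetilde\sigma_t$ have degree at most $1$ in $\xi$. Thus $B(q)=Q_1\cdots Q_s$.

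Let $\Omega\subset\Lambda$ be finite. We call $(q,u)$ \emph{good for $\Omega$} if the numbers $u_j+k$, taken over the rows $(j,k)$ of $\Omega$, are pairwise distinct and $q$ is admissible for $P(u+\Omega)$. This is a non-empty open condition on $(q,u)$.

\begin{definition}[Twisted sum]
Let $(q,u)$ be good for $\Omega$ and let $n\geq0$. A \emph{twisted sum of weight $n$ over $u+\Omega$} is a function on $\pi^{-1}(P(u+\Omega))$ whose value at a point $(\xi,\eta)$ above $P(u+v)$ is
$$\sum_{j=1}^3 g_{j,v_j}(\xi)\,\frac{\sigma_{u_j+v_j}(\xi)^{n+1}}{Q'_{u_j+v_j}(\xi,\eta)} .$$
Here the \emph{coefficients} $g_{j,k}$, one for each row of $\Omega$, are polynomials in $\xi$ of degree at most $C$. The denominators are non-zero by \eqref{eq:cubic}.
\end{definition}

Consider the hexagon
$$H=\{11v:\ v\in\Lambda,\ |v_1|,|v_2|,|v_3|\leq 3C+2\}.$$

\begin{lemma}\label{lem:hexagon}
There is an integer $n_0\geq0$ such that, for each $n\geq n_0$, a general pair $(q,u)$ has the following property. If a twisted sum of weight $n$ over $u+H$ is identically zero, then all its coefficients are zero.
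\end{lemma}
\begin{proof}
The property says that a certain matrix has independent columns, so it is open among good pairs. It suffices to verify it for one $u$, chosen with $u_i-u_j\notin\Z$ for $i\neq j$, and for the triple \eqref{eq:sym} with the entries of $T$ independent indeterminates.

For $v\in H$ let $\xi_v$ be a root of \eqref{eq:quadratic} with $P=P(u+v)$. The discriminants $T_1(P)^2-4T_0(P)T_2(P)$ are quadratic forms of rank $3$ in the entries of $T$, with different kernels for different $P$. So they are pairwise non-proportional irreducible polynomials. Consequently the field $\mathbb L=\K(T)(\xi_v:v\in H)$ has degree $2^{|H|}$ over $\K(T)$. For each $v$ it has an automorphism over $\K(T)$ which moves $\xi_v$ and fixes all the other $\xi_{v'}$.

Every row of $H$ contains at least $3(C+1)$ points of $H$, and every point lies on three rows. By Hall's marriage theorem, we can select $C+1$ points in each row with no point selected twice. Let $H'$ be the set of selected points. Evaluating twisted sums at the points with first coordinates $\xi_v$, $v\in H'$, gives a square matrix over $\mathbb L$. Its columns come in blocks of $C+1$, one block for each row of $H$. Laplace expansion along these blocks expresses the determinant as
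\begin{equation}\label{eq:det}
\sum_\alpha c_\alpha h_\alpha^{n+1},\qquad h_\alpha=\prod_{v\in H'}\sigma_{t(\alpha,v)}(\xi_v).
\end{equation}
Here $\alpha$ runs through the maps which assign to each $v\in H'$ one of its three rows $(j,v_j)$ and use each row of $H$ exactly $C+1$ times, and $t(\alpha,v)=u_j+v_j$. At least one such map exists. The element $c_\alpha$ does not depend on $n$. Up to sign, it is a product of Vandermonde determinants in the $\xi_v$ divided by values of the $Q'_t$, so $c_\alpha\neq0$. Also $h_\alpha\neq0$, because $\xi_v\notin\K(T)$.

For $t\neq t'$ the linear polynomials $\sigma_t,\sigma_{t'}$ are independent over $\K(T)$, since $\ell_t,\ell_{t'}$ are independent and $T$ is generic. So $\sigma_t/\sigma_{t'}$ takes different values at $\xi_v$ and at its conjugate. If $\alpha$ and $\alpha'$ differ at $v$, it follows that the automorphism moving $\xi_v$ also moves $h_\alpha/h_{\alpha'}$. In particular $h_\alpha/h_{\alpha'}\notin\K$. Since the characteristic is $0$, a general $\K$-linear combination $\partial$ of the partial derivatives in the entries of $T$ makes the elements $\partial h_\alpha/h_\alpha$ pairwise distinct.

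The expression $\partial^k(c_\alpha h_\alpha^{n+1})/h_\alpha^{n+1}$ is a polynomial in $n$ of degree at most $k$, in which $n^k$ has coefficient $c_\alpha(\partial h_\alpha/h_\alpha)^k$. Hence the Wronskian of the summands in \eqref{eq:det}, divided by $\prod_\alpha h_\alpha^{n+1}$, is a polynomial in $n$. Its top coefficient is $\prod_\alpha c_\alpha$ times the Vandermonde determinant of the $\partial h_\alpha/h_\alpha$, which is non-zero. For all large $n$ the summands are thus linearly independent over $\K$, and \eqref{eq:det} is non-zero.
\end{proof}

Put $\kappa=(C+1)(11C+6)$, and expand $Q_t^{\,n}=\sum_{k=0}^{3n}J_k(\xi,\eta)\,t^k$.

\begin{lemma}\label{lem:syzygy}
For each $n\geq0$ and general $q$, the tuples $(\mu_0,\dots,\mu_{3n})$ of polynomials in $\xi$ of degree at most $C$ satisfying $\sum_k\mu_kJ_k=0$ form a vector space of dimension at most $\kappa$.
\end{lemma}
\begin{proof}
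The dimension is upper semicontinuous on the space of all triples, so we may take $q=(1,\xi,\eta)$. Then $Q_t=t^3+t\xi+\eta$. Write $\mu_k=\sum_{j=0}^C\mu_{k,j}\xi^j$, and fix $k$ with $3C\leq k\leq 3n-6C-6$.

Let $c$ be an integer with $\max(0,(k-n)/2)\leq c\leq k/3$. There are at least $C+1$ such integers. Put $a=k-3c\geq0$ and $b=n-a-c\geq0$. The coefficient of $\xi^a\eta^b$ in the given relation yields
$$\sum_{j=0}^{\min(a,C)}\frac{n!}{(a-j)!\,b!\,(c+j)!}\,\mu_{k+2j,j}=0 .$$
Multiplying by $a!\,b!\,(c+C)!/n!$, we get
$$\sum_{j=0}^C\mu_{k+2j,j}\,f_j(c)=0,\qquad f_j(c)=\prod_{i=0}^{j-1}(k-3c-i)\prod_{i=j+1}^{C}(c+i).$$
The $f_j$ have degree $C$, so this holds identically in $c$. They are linearly independent: for $0\leq l\leq C$ and $c=(k-l)/3$, we have $f_l(c)\neq0$ and $f_j(c)=0$ for all $j>l$. Hence $\mu_{k+2j,j}=0$ for all $j$.

Letting $k$ vary, we find that $\mu_k=0$ for $5C\leq k\leq 3n-6C-6$. At most $11C+6$ indices remain.
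\end{proof}

\begin{lemma}\label{lem:twisted}
Fix $s\geq3$, an integer $n$ with $0\leq n\leq s-2$, and a finite set $\Omega\subset\Lambda$. For general $q$, and then for general $(u^0,\dots,u^\kappa)\in U^{\kappa+1}$, the following holds. If a polynomial $G$ with
\begin{equation}\label{eq:degrees}
\deg_\xi G\leq s+n+C,\qquad \deg_\eta G\leq s-n-2
\end{equation}
vanishes above $S$ and above $P(u^l+\Omega)$ for $l=1,\dots,\kappa$, then $G/B(q)$ is a twisted sum of weight $n$ over $u^0+\Omega$.
\end{lemma}
\begin{proof}
Take $q$ admissible for $S$, satisfying Lemma \ref{lem:syzygy}, and with $Q_1,\dots,Q_s$ irreducible. Let $U^\circ$ be the open set of $u\in U$ such that $(q,u)$ is good for $\Omega$ and $B$ has no zero in $P(u+\Omega)$. For general $q$ it is non-empty.

Let $M$ be the space of polynomials which satisfy \eqref{eq:degrees} and vanish above $S$. For $u\in U^\circ$ let $M(u)\subseteq M$ consist of those $G$ for which $G/B(q)$ is a twisted sum of weight $n$ over $u+\Omega$. We first show that all the $M(u)$ contain a common subspace of codimension at most $\kappa$.

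Let $G\in M$, and put $\eta_i=-\widetilde\sigma_i/\sigma_i\in\K(\xi)$. The polynomial
$$\sigma_i^{s-1}\prod_{j\neq i}Q_j(\xi,\eta_i)$$
is non-zero and has degree at most $2s-2$. It has $2s-2$ distinct roots, namely the first coordinates of the points of $\pi^{-1}(S)$ on $Q_i=0$. So it divides $\sigma_i^{s-n-2}G(\xi,\eta_i)$, which is a polynomial of degree at most $2s-2+C$. Let $p_i$ be the quotient, so that $\deg p_i\leq C$. Partial fractions in $\eta$ give
\begin{equation}\label{eq:partial}
\frac{G}{B(q)}=\sum_{i=1}^s\frac{p_i\,\sigma_i^{n+1}}{Q_i}=\sum_{i=1}^s\frac{p_i\,\sigma_i^{n}}{\eta-\eta_i}.
\end{equation}
The left side has degree at most $-n-2$ in $\eta$. Expanding at $\eta=\infty$, we get $\sum_ip_i\sigma_i^n\eta_i^k=0$ for $0\leq k\leq n$, and hence $\sum_ip_iQ_i^{\,n}=0$. In other words, the polynomials $\mu_k=\sum_i i^kp_i$ satisfy $\sum_{k=0}^{3n}\mu_kJ_k=0$. They depend linearly on $G$. By Lemma \ref{lem:syzygy}, the subspace
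$$M^0=\{G\in M:\ \mu_0=\dots=\mu_{3n}=0\}$$
has codimension at most $\kappa$.

For $G\in M^0$, the rational function $g(t)=\sum_ip_i/(t-i)=\sum_{k\geq0}\mu_kt^{-k-1}$ has degree at most $-3n-2$ in $t$. Fix a point above $P(u+v)$, where $u\in U^\circ$ and $v\in\Omega$. At this point $Q_t$ is a cubic in $t$ with simple roots $u_j+v_j$, and $g(t)\sigma_t^{n+1}/Q_t$ has degree at most $-2$. So its residues at the finite poles add up to zero. By \eqref{eq:partial}, this says that
$$\frac{G}{B(q)}=-\sum_{j=1}^3 g(u_j+v_j)\,\frac{\sigma_{u_j+v_j}^{n+1}}{Q'_{u_j+v_j}}$$
at the point. Each $g(u_j+v_j)$ is a polynomial in $\xi$ of degree at most $C$ depending only on the row $(j,v_j)$. Thus $M^0\subseteq M(u)$.

The dimension of $M(u^1)\cap\dots\cap M(u^k)$ is a constructible function on $(U^\circ)^k$. Let $d_k$ be its general value, with $d_0=\dim M$. Then $d_0\geq d_1\geq\dots\geq d_{\kappa+1}\geq d_0-\kappa$, so $d_k=d_{k+1}$ for some $k\leq\kappa$. For general $(u^0,\dots,u^\kappa)$ it follows that
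$$M(u^1)\cap\dots\cap M(u^\kappa)\subseteq M(u^0).$$
A polynomial $G$ as in the statement belongs to the left side, because the zero function is a twisted sum.
\end{proof}

Lemmas \ref{lem:hexagon} and \ref{lem:twisted} also hold, with the same $n_0$ and $\kappa$, after interchanging the roles of $\xi$ and $\eta$.

\section{The non-containment result}
The Main Theorem is the case $r=r_0$, $\nu=0$ of the following statement.

\begin{theorem}\label{thm:main}
Let $r_0\geq2$ and $\nu\geq0$ be integers. There is a finite set of pairwise disjoint lines in $\P^3$ whose ideal $I$ satisfies
$$\m^\nu\, I^{(2r-1)}\nsubseteq I^r\qquad\text{for all } 2\leq r\leq r_0 .$$
\end{theorem}
\begin{proof}
\emph{Step 1. The constants.} Put $C=2r_0+\nu$, and let $H$, $n_0$ and $\kappa$ be as in Section \ref{sec:twisted}. Put $\delta=C+n_0$, and let $D$ be given by Lemma \ref{lem:rigid} for $d=3\delta+4$. Choose a finite set
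$$V_1\subset(1,2,-3)+11\Lambda$$
on which no non-zero polynomial on $U$ of degree at most $D'=r_0(D+3\delta+3)$ vanishes identically. Put $v^*=(2,4,-6)$ and $V=V_1\cup\{v^*\}$.

Let $W\subset\Lambda_0$ be given by Lemma \ref{lem:rigid} for $V$. For each row $(j,k)$ of $V$, choose a permutation $c$ of $(k,-k,0)$ with $c_j=k$, and enlarge $W$ by the set $c+H\subset\Lambda_0$. Finally put
$$\Omega=V\cup W,\qquad m=2r_0-1,\qquad s=3m(\kappa+1)|\Omega| .$$

\emph{Step 2. The arrangement.} Choose a general triple $q$, and then a general tuple $(u^0,\dots,u^\kappa)$, so that the following finitely many conditions hold.
\begin{itemize}
\item[(a)] The numbers $u^l_j+k$, for $0\leq l\leq\kappa$ and $(j,k)$ a row of $\Omega$, are pairwise distinct and different from $1,\dots,s$.
\item[(b)] The triple $q$ is admissible for $S\cup\bigcup_{l=0}^\kappa P(u^l+\Omega)$. The forms $Q_1,\dots,Q_s$ are irreducible, and $q_0,q_1,q_2,xz$ are linearly independent.
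\item[(c)] For $n_0\leq n\leq s-2$, the conclusion of Lemma \ref{lem:twisted} holds, and so does that of Lemma \ref{lem:hexagon} for all pairs $(q,u^0+c)$ with $c$ as in Step 1. The same is true with $\xi$ and $\eta$ interchanged.
\end{itemize}
Put
$$Z=S\ \cup\ P(u^0+W)\ \cup\ \bigcup_{l=1}^\kappa P(u^l+\Omega),$$
and let $I$ be the ideal of the lines $L_p$, $p\in\pi^{-1}(Z)$. They are pairwise disjoint by (b) and Lemma \ref{lem:lines}. We refer to the points above $P(u^0+V)$ as \emph{test points}.

Apply Lemma \ref{lem:A} to the set $E$ of numbers in (a), with
$$\theta(u^0_j+k)=\gamma(k),\qquad \theta(u^l_j+k)=0\quad\text{for } l\geq1 .$$
The resulting form $A$ vanishes on $S$, has order at least $m$ at all other points of $Z$, and satisfies
\begin{equation}\label{eq:AB}
(A/B)(P(u^0+v))=\varphi(v)\qquad\text{for } v\in V.
\end{equation}
Fix $r$ with $2\leq r\leq r_0$. Since $B$ has order $2$ at the points of $S$, Lemma \ref{lem:lines} gives
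$$F=A(q)B(q)^{r-1}\in I^{(2r-1)}.$$

Assume that $x^\nu F\in I^r$. Then $x^\nu F$ is a sum of products $G_1\cdots G_r$ of non-zero forms $G_i\in I$ of bidegrees $(s+a_i,s+b_i)$, where $\sum_i(a_i+b_i)=\nu$. Each $G_i$ vanishes at $2s-2$ points of each irreducible curve $Q_j=0$. If $a_i+b_i<-2$, then B\'ezout's theorem makes $G_i$ divisible by $B(q)$, which is impossible for reasons of degree. Hence
\begin{equation}\label{eq:range}
-2\leq a_i+b_i\leq \nu+2(r-1)\leq C-2 .
\end{equation}
In the next two steps, $G$ denotes one such factor, of bidegree $(s+a,s+b)$.

\emph{Step 3. Unbalanced factors vanish at the test points.} Suppose that $b\leq-n_0-2$, and put $n=-b-2$. Then $n_0\leq n\leq s-2$, and $a\leq n+C$ by \eqref{eq:range}. By Lemma \ref{lem:twisted}, the function $G/B(q)$ is a twisted sum of weight $n$ over $u^0+\Omega$. It vanishes over each set $u^0+c+H$ from Step 1. By Lemma \ref{lem:hexagon}, its coefficient is therefore zero on every row of $V$. So $G$ vanishes at all test points. The case $a\leq-n_0-2$ is symmetric.

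\emph{Step 4. The remaining factors.} Suppose that $a,b\geq-n_0-1$. Then $a,b\leq\delta$ by \eqref{eq:range}, so the polynomial $G$ can be regarded as a form of bidegree $(s+\delta,s+\delta)$.

The forms $q_0,q_1,q_2$ and $q_3=xz$ embed $\P^1\times\P^1$ as a quadric surface. Its equation can be taken monic in $q_3$, because $q_0,q_1,q_2$ have no common zero. Thus
$$G=G'(q)+q_3\,G''(q),$$
where $G'$ and $G''$ are forms on $\P^2$ of degrees $s+\delta$ and $s+\delta-1$. Put $\zeta=q_3/q_0$, which equals $1/q_0$ in our chart. At a point above $P\in Z\cup P(u^0+V)$ we have
$$\zeta^{s+\delta}G=G'(P)+\zeta\,G''(P),\qquad \zeta^sB(q)=B(P).$$
The function $\zeta$ takes distinct non-zero values at the two points above $P$. Hence both $G'$ and $G''$ vanish on $Z$. Apply Lemmas \ref{lem:rowsum} and \ref{lem:rigid} to each of them. We obtain polynomials $\Theta',\Theta''$ of degree at most $D$ such that
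\begin{equation}\label{eq:balanced}
\Delta\,\zeta^\delta\,\frac{G}{B(q)}=\bigl(\Theta'(v)+\zeta\,\Theta''(v)\bigr)\,\varphi(v)
\end{equation}
at both points above $P(u^0+v)$, for every $v\in V$. Here and below $\Delta=\Delta(u^0+v)$.

\emph{Step 5. The contradiction.} Divide the assumed expression for $x^\nu F$ by $B(q)^r$ and evaluate it at the test points. By Step 3, the products containing an unbalanced factor disappear. Using \eqref{eq:AB} and \eqref{eq:balanced}, and cancelling $\varphi(v)\neq0$, we get
\begin{equation}\label{eq:final}
\Delta^r\zeta^{r\delta}=\Xi(v,\zeta)\,\varphi(v)^{r-1}
\end{equation}
at all test points, for some polynomial $\Xi$. If the coordinates of $v$ have weight $1$ and $\zeta$ has weight $3$, then $\Xi$ has weighted degree at most $r(D+3)$.

At the points above $P(u^0+v)$, the equation of the quadric reads
\begin{equation}\label{eq:zeta}
\zeta^2=e_1(v)\,\zeta+e_2(v),
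\end{equation}
with polynomials $e_1,e_2$ of degrees at most $3$ and $6$. Modulo this relation,
$$\Delta^r\zeta^{r\delta}-11^{r-1}\,\Xi\ \equiv\ \Xi'(v)+\zeta\,\Xi''(v),$$
where $\Xi'$ and $\Xi''$ have degree at most $D'$. For $v\in V_1$ we have $\varphi(v)=11$, so by \eqref{eq:final} the right side vanishes for two different values of $\zeta$. Thus $\Xi'$ and $\Xi''$ vanish on $V_1$, and hence identically.

It follows that $\Delta^r\zeta^{r\delta}=11^{r-1}\,\Xi$ also holds above $P(u^0+v^*)$. But there \eqref{eq:values} and \eqref{eq:final} give $\Delta^r\zeta^{r\delta}=22^{r-1}\,\Xi$. Since $\Delta$ and $\zeta$ are non-zero at these points, we get $2^{r-1}=1$, a contradiction. So $x^\nu F\notin I^r$.
\end{proof}

\section{Further generalizations}
Neither $r_0$ nor $\nu$ in Theorem \ref{thm:main} can be made infinite. Bisui, H\`a and Mahato \cite[Theorem 1.2]{BHM26} prove that the containment in Conjecture \ref{conj} holds for each fixed radical ideal once $r$ is large. Moreover, for disjoint lines and fixed $r$ the module $I^{(r)}/I^r$ has finite length, so it is killed by a power of $\m$. Some restriction on the characteristic is needed as well, since in characteristic $p$ the containment $I^{(2r-1)}\subseteq I^r$ holds whenever $r$ is a power of $p$, see \cite[Section 8.4]{PSC}.

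\begin{remark}
For $\K=\mathbb C$ the lines in Theorem \ref{thm:main} can be taken real. Take real $u^0,\dots,u^\kappa$ satisfying (a). The quadratics \eqref{eq:quadratic} at the points of $Z$ have positive discriminants for general real $T_0,T_1$ and $T_2=-T_0$, and hence also for nearby invertible $T$. So $\pi^{-1}(Z)$ is real for a non-empty Euclidean open set of real parameters $q,u^0,\dots,u^\kappa$. Euclidean open sets of real points are Zariski dense, so the choices in Step 2 can be made inside this set.
\end{remark}

Our arrangements are very large, and we have not tried to minimize the number of lines. We also leave the following questions open.

\begin{problem}
Is there a smooth \emph{irreducible} curve in $\P^3$ with $I^{(3)}\nsubseteq I^2$? For $N\geq4$ and $r\geq2$, are there pairwise disjoint lines in $\P^N$ with $I^{((N-1)r-1)}\nsubseteq I^r$?
\end{problem}

\end{document}
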